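\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\allowdisplaybreaks

\begin{document}

\title[Ericksen--Leslie without director diffusion]{Global well-posedness of the planar Ericksen--Leslie system without director diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{76A15, 76D03, 35Q35}
\keywords{Ericksen--Leslie system; liquid crystals; partial dissipation; global regularity; uniqueness.}

\begin{abstract}
We study the Ericksen--Leslie system in $\R^2$ for a planar director, with general Leslie stress and arbitrary Frank constants, when the relaxation term is removed from the director equation. The director is then only carried and turned by the fluid. In the tumbling regime, we prove that every finite-energy datum has a unique global weak solution, that this solution is smooth for positive times, and that its energy tends to zero. The estimates are uniform in the relaxation rate $\gamma$, and they give convergence at rate $O(\gamma)$ as $\gamma\to0$. The missing dissipation is recovered from the pairing of the vorticity with the director angle, and from a Liouville theorem based on Aleksandrov's maximum principle.
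\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the two-dimensional Ericksen--Leslie system for nematic liquid crystals \cite{Er,Le}, in the case where the director equation contains no diffusion.

With diffusion, the two-dimensional theory is well developed. Global weak solutions with finitely many singular times were constructed in \cite{LLW,HX,HLW,WW}. Their uniqueness for general Leslie stress was proved by Li--Titi--Xin \cite{LTX} for nearly equal Frank constants, and by Wang--Wang--Zhang \cite{WWZ} for arbitrary ones. For the simplified system, a sphere-valued director can blow up \cite{LLWWZ}, while directors confined to a hemisphere or a circle give global regular solutions \cite{LeiLiZhang,GHLL}. In all these works the second derivatives of the director are controlled by the relaxation term, and the estimates degenerate as its coefficient tends to zero. If this term is dropped from the simplified system, a director $(\cos\theta,\sin\theta)$ satisfies
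\begin{equation}\label{MHD}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=-\Delta\theta\,\nabla\theta,\qquad
\partial_t\theta+u\cdot\nabla\theta=0,\qquad \dv u=0 .
\end{equation}
This is viscous non-resistive magnetohydrodynamics, with magnetic field $\nabla^\perp\theta$. For \eqref{MHD} and related viscoelastic systems, the global regularity theorems known to us concern data near equilibria; see \cite{LinLiuZhang,LXZ}. Large-data results such as \cite{LM,CM} treat models whose stress involves no spatial derivative of the transported quantity.

We show that Leslie's full theory behaves quite differently. Write $n=(\cos\theta,\sin\theta)$ for the director and $m=(-\sin\theta,\cos\theta)$. We consider in $\R^2$ the system
\begin{align}
&\partial_tu+u\cdot\nabla u+\nabla p=\dv\big(\A(\theta)\nabla u-hK(\theta)\big)-h\nabla\theta,\qquad \dv u=0,\label{M1}\\
&\partial_t\theta+u\cdot\nabla\theta=K(\theta):\nabla u+\gamma h,\label{M2}
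\end{align}
where $(\nabla u)_{ij}=\partial_ju^i$, and $\gamma\ge0$ is the relaxation rate, that is, the inverse of the rotational viscosity. The Oseen--Frank density, with constants $k_1,k_3>0$, is
\[
\tfrac12\big(k_1(\dv n)^2+k_3(\curl n)^2\big)=\tfrac12a(\theta)\nabla\theta\cdot\nabla\theta,\qquad a=k_3\,n\otimes n+k_1\,m\otimes m,
\]
and the molecular field is
\begin{equation}\label{h}
h=a(\theta):\nabla^2\theta+q,\qquad q=\tfrac12a'(\theta)\nabla\theta\cdot\nabla\theta=(k_3-k_1)(n\cdot\nabla\theta)(m\cdot\nabla\theta).
\end{equation}
The flow turns the director according to Jeffery's law with tumbling parameter $\lambda$:
\[
K=\tfrac{1+\lambda}2\,m\otimes n-\tfrac{1-\lambda}2\,n\otimes m,\qquad\text{so that}\quad K:M=m\cdot(M_a+\lambda M_s)n .
\]
Here $M_s$ and $M_a$ are the symmetric and skew parts of a matrix $M$. The viscous stress is
\begin{equation}\label{visc}
\A M=\mu_4M_s+\alpha(n\cdot M_sn)\,n\otimes n+\beta\,(M_sn\otimes n)_s,\qquad \mu_4>0,\quad\alpha,\beta\ge0 .
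\end{equation}
For $\gamma>0$, and up to a factor $2$ in the Frank constants, this is the system of \cite{LTX} for $d=(n,0)$, under the assumptions made there on the Leslie coefficients. In the notation of that paper,
\[
\gamma=-\frac1{\lambda_1},\quad\lambda=-\frac{\lambda_2}{\lambda_1},\quad\alpha=\mu_1-\frac{\lambda_2^2}{\lambda_1},\quad\beta=\mu_5+\mu_6+\frac{\lambda_2^2}{\lambda_1}.
\]
Our main concern is the case $\gamma=0$, in which \eqref{M2} is a transport equation. The material is called \emph{tumbling} if $|\lambda|<1$.

Let $H$ and $V$ be the spaces of divergence-free fields in $L^2(\R^2)$ and $H^1(\R^2)$. We prescribe
\begin{equation}\label{ic}
(u,\theta)|_{t=0}=(u_0,\theta_0)\in H\times H^1(\R^2).
\end{equation}
We write $\|\cdot\|_q$ for the $L^q(\R^2)$ norm, $\|\cdot\|=\|\cdot\|_2$, $\int=\int_{\R^2}dx$ and $\nabla^\perp=(-\partial_2,\partial_1)$. We also set
\[
E=\frac12\int\big(|u|^2+a(\theta)\nabla\theta\cdot\nabla\theta\big),\qquad Y=\|\nabla u\|^2+\|\nabla^2\theta\|^2 .
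\]
The constants $c,C>0$ depend only on $k_1,k_3,\lambda,\mu_4,\alpha,\beta$, unless further dependence is indicated. They never depend on $\gamma\in[0,1]$. We use the class of weak solutions of \cite{LTX}.

\begin{definition}
A pair $(u,\theta)$ is a weak solution of \eqref{M1}--\eqref{M2} on $[0,T]$ if

(i) $u\in C([0,T];H)\cap L^2(0,T;V)$ and $\theta\in C([0,T];H^1)\cap L^2(0,T;H^2)$;

(ii) \eqref{M2} holds in distributions, and \eqref{M1} holds when tested with divergence-free fields in $C_0^\infty(\R^2\times(0,T))$.
\end{definition}

\begin{remark}
By Ladyzhenskaya's inequality $\|f\|_4^2\le C\|f\|\|\nabla f\|$, a weak solution satisfies
\begin{equation}\label{basic}
\|u\|_4^4+\|\nabla\theta\|_4^4+\|h\|^2+\|\partial_t\theta\|^2\le C(1+E)Y .
\end{equation}
Moreover, $h\nabla\theta$ equals $\dv(\nabla\theta\otimes a\nabla\theta)$ up to a gradient, so $\partial_tu\in L^2(0,T;V')$. We may therefore test \eqref{M1} with $u$ and \eqref{M2} with $-h$. This gives
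\begin{equation}\label{energy}
E(t)+\int_s^t\!\!\int\big(\A\nabla u:\nabla u+\gamma h^2\big)=E(s),\qquad s\le t .
\end{equation}
Note that $\int\A\nabla v:\nabla v\ge\frac{\mu_4}2\|\nabla v\|^2$ for all $v\in V$.
\end{remark}

Our main result is the following.

\begin{theorem}\label{main}
Let $k_1,k_3>0$ be arbitrary, assume \eqref{visc}, and let $|\lambda|<1$. For every $\gamma\in[0,1]$, in particular for $\gamma=0$, and for all data \eqref{ic}, the system \eqref{M1}--\eqref{M2} has exactly one weak solution on each interval $[0,T]$. Furthermore:

(i) The solution is smooth in $\R^2\times(0,\infty)$, and $E(t)\to0$ as $t\to\infty$.

(ii) For every $E_0$ there is $\Lambda(E_0)<\infty$, independent of $\gamma$, such that $E(0)\le E_0$ implies
\begin{equation}\label{mainbound}
\int_0^\infty Y(t)\,dt+\sup_{t>0}\,tY(t)\le\Lambda(E_0).
\end{equation}

(iii) Two solutions $(u_i,\theta_i)$, with rates $\gamma_i\in[0,1]$ and initial energies at most $E_0$, satisfy on $[0,T]$
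\begin{multline*}
\|(u_1-u_2)(t)\|_{H^{-1}}+\|(\theta_1-\theta_2)(t)\|\\
\le C(E_0,T)\big(\|(u_1-u_2)(0)\|_{H^{-1}}+\|(\theta_1-\theta_2)(0)\|+|\gamma_1-\gamma_2|\big).
\end{multline*}
\end{theorem}

When $\gamma=0$, the identity \eqref{energy} gives no dissipation of the director, and yet the director becomes smooth at once and loses all its elastic energy. To our knowledge, this is the first large-data global regularity theorem for a nematic flow with Frank elasticity and no director diffusion. For a fixed $\gamma>0$, the new content is the uniformity in (ii) and (iii).

The proof starts from the quantity
\[
X=\int u\cdot\nabla^\perp\theta=-\int\omega\,\theta,\qquad\omega=\curl u,
\]
which is bounded by the energy. In $X'$ the Ericksen force drops out and the two transport terms cancel. The Leslie torque $hK$ leaves a term whose leading part controls $\|\nabla^2\theta\|^2$, provided $|\lambda|<1$. For $k_1=k_3$ this gives $\int_0^\infty Y\le CE(0)$. For $k_1\ne k_3$ there is an error $\|\nabla\theta\|_4^4$, which is critical and cannot be absorbed for large data. We show instead that a fixed amount of $\int Y\,dt$ always costs a fixed amount of viscous dissipation. If it did not, a limit of solutions would be a nonconstant director at rest, in which the Ericksen force balances the Leslie torque. This balance says that $h$ solves the adjoint of an elliptic equation in non-divergence form, with a drift in $L^2$. Aleksandrov's estimate has exactly the scaling needed to exclude such a state.

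Several of the tools are borrowed. The functional $X$ is a compensating function in the sense of Shizuta--Kawashima \cite{SK}, and its exact cancellations resemble those in the entropy of Bresch--Desjardins--Lin \cite{BDL} for capillary fluids. Elgindi--Rousset \cite{ER} used the coupling between velocity and stress to transfer dissipation in Oldroyd-B models, in the opposite direction. The local energy inequality for $\|\nabla\theta\|_4$ is Struwe's \cite{St}. Uniqueness is proved one derivative below the energy, which is the idea of \cite{LTX}. An energy adapted to the anisotropy was used at negative regularity in \cite{WWZ}.

\begin{remark}
(i) The condition $|\lambda|<1$ is sharp for the smoothing mechanism. Let $\gamma=0$ and linearize at a constant state. With $b$ as in \eqref{b} below, the modes $e^{ik\cdot x+st}$ satisfy
\[
s^2+\nu(k)|k|^2s+|k|^{-2}(ak\cdot k)(bk\cdot k)^2=0,\qquad\nu(k)\ge\mu_4/2 .
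\]
If $|\lambda|\ge1$, then $bk\cdot k=0$ in some direction, and the corresponding director modes are undamped at every frequency. In \eqref{MHD}, where $K=0$, this happens in all directions.

(ii) Theorem \ref{main} is limited to planar directors in two dimensions. It says nothing about $|\lambda|\ge1$, about \eqref{MHD}, or about the existence and uniqueness questions in three dimensions. For a sphere-valued director with $\gamma=\lambda=0$, the third component is merely transported, and our method does not reach it.
\end{remark}

We close this section with two identities and a reformulation of the system. A direct computation shows that, for every scalar function $\psi$,
\begin{equation}\label{b}
K:\nabla\nabla^\perp\psi=b:\nabla^2\psi,\qquad b=b_1\,n\otimes n+b_2\,m\otimes m,\qquad b_{1,2}=\tfrac{1\pm\lambda}2>0 .
\end{equation}
For a symmetric matrix $S$, written in the frame $(n,m)$,
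\[
(a:S)(b:S)=k_3b_1S_{nn}^2+k_1b_2S_{mm}^2+(k_3b_2+k_1b_1)\big(S_{nm}^2+\det S\big).
\]
The coefficient of $\det S$ is constant, and $\int\det\nabla^2\zeta=0$. Hence, for every measurable angle $\phi$ and every $\zeta\in H^2$,
\begin{equation}\label{acute}
\int\big(a(\phi):\nabla^2\zeta\big)\big(b(\phi):\nabla^2\zeta\big)\ge c\|\nabla^2\zeta\|^2 .
\end{equation}
Finally, with $\mathbb P$ the Leray projector, the system reads
\begin{equation}\label{quasi}
\begin{aligned}
\partial_tu&=\mathbb P\dv\big(\A\nabla u-(a:\nabla^2\theta)K+N\big),&N&=-qK-u\otimes u-\nabla\theta\otimes a\nabla\theta,\\
\partial_t\theta&=K:\nabla u+\gamma\,a:\nabla^2\theta+R,&R&=\gamma q-u\cdot\nabla\theta .
\end{aligned}
\end{equation}
The terms $N$ and $R$ are quadratic forms in $(u,\nabla\theta)$. All coefficients are smooth $2\pi$-periodic functions of $\theta$.

\section{Proof of Theorem \ref{main}}

We begin with the principal part of \eqref{quasi}. Let $I$ be a bounded time interval and let $\phi\in L^2(I;H^2)\cap H^1(I;L^2)$. With all coefficients evaluated at $\phi$, consider
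\begin{equation}\label{lin}
\partial_tv=\mathbb P\dv\big(\A\nabla v-(a:\nabla^2\zeta)K+F\big),\qquad
\partial_t\zeta=K:\nabla v+\gamma\,a:\nabla^2\zeta+G .
\end{equation}
Let $\mathcal W$ be the space of pairs with $v\in L^2(I;V)\cap H^1(I;V')$ and $\zeta\in L^2(I;H^2)\cap H^1(I;L^2)$. Set
\begin{gather*}
\mathcal E(v,\zeta)=\int\Big(\tfrac12|v|^2+\tfrac12a(\phi)\nabla\zeta\cdot\nabla\zeta-\kappa\,v\cdot\nabla^\perp\zeta\Big),\\
\mathcal D=\|\nabla v\|^2+\|\nabla^2\zeta\|^2,\qquad \rho_\phi=\|\nabla\phi\|_4^4+\|\partial_t\phi\|^2 .
\end{gather*}
The following lemma is proved in the Appendix.

\begin{lemma}\label{linear}
There is $\kappa>0$, independent of $\phi$ and $\gamma$, such that $\mathcal E$ is comparable to $\|v\|^2+\|\nabla\zeta\|^2$ and the following holds. Let $(v,\zeta)\in\mathcal W$ solve \eqref{lin} with $(F,G)=f_1+f_2$.

(i) If $f_1\in L^2(I;L^2)$ and $f_2\in L^{4/3}(I;W^{1,4/3})$, then
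\[
\mathcal E'+c\mathcal D\le C\rho_\phi\mathcal E+C\|f_1\|^2+C\|\nabla f_2\|_{4/3}\,\mathcal E^{1/4}\mathcal D^{1/4}.
\]

(ii) Suppose also that $\partial_k(v,\zeta)\in\mathcal W$ for $k=1,2$, that $f_1\in L^2(I;H^1)$, and that $f_2\in L^{4/3}(I;W^{2,4/3})$. Put
\[
\Phi=\|\zeta\|^2+\mathcal E(v,\zeta)+\sum_k\mathcal E(\partial_kv,\partial_k\zeta),\qquad\Psi=\|v\|_{H^2}^2+\|\zeta\|_{H^3}^2 .
\]
Then $\Phi$ is comparable to $\|v\|_{H^1}^2+\|\zeta\|_{H^2}^2$, and
\[
\Phi'+c\Psi\le C(1+\rho_\phi)\Phi+C\|f_1\|_{H^1}^2+C\|f_2\|_{W^{2,4/3}}\,\Phi^{1/4}\Psi^{1/4}.
\]
\end{lemma}

Its first consequence is a stability estimate, and hence uniqueness.

\begin{lemma}\label{stability}
Let $(u_i,\theta_i)$, $i=1,2$, be weak solutions on $[0,T]$ with rates $\gamma_i\in[0,1]$, energies at most $E_0$, and $\int_0^TY_i\le L$. Then $w=u_1-u_2$ and $\delta=\theta_1-\theta_2$ satisfy
\begin{multline*}
\sup_{[0,T]}\big(\|w\|_{H^{-1}}^2+\|\delta\|^2\big)+\int_0^T\big(\|w\|^2+\|\nabla\delta\|^2\big)\\
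\le C(E_0,L,T)\big(\|w(0)\|_{H^{-1}}^2+\|\delta(0)\|^2+|\gamma_1-\gamma_2|^2\big).
\end{multline*}
\end{lemma}

\begin{proof}
Put $A=\sum_i(|u_i|+|\nabla\theta_i|)$ and $B=A^2+\sum_i(|\nabla u_i|+|\nabla^2\theta_i|)$. By \eqref{quasi}, the pair $(w,\delta)$ solves \eqref{lin} with $\phi=\theta_1$, $\gamma=\gamma_1$ and forcing $f+(0,(\gamma_1-\gamma_2)h_2)$, where
\[
|f|\le CA(|w|+|\nabla\delta|)+CB|\delta| .
\]
Let $(v,\zeta)=(1-\Delta)^{-1}(w,\delta)$. For each coefficient $\sigma=\sigma(\theta_1)$ in \eqref{lin} we use the identity
\[
(1-\Delta)^{-1}\big[\sigma(1-\Delta)g\big]=\sigma g+(1-\Delta)^{-1}\big[2\nabla\sigma\cdot\nabla g+g\Delta\sigma\big],
\]
with $g$ a component of $\nabla v$ or $\nabla^2\zeta$. It shows that $(v,\zeta)$ solves \eqref{lin} with forcing $f_1+f_2$, where
\[
f_1=(1-\Delta)^{-1}\big(0,(\gamma_1-\gamma_2)h_2\big),\qquad f_2=(1-\Delta)^{-1}f_*,
\]
\[
|f_*|\le|f|+CA\big(|\nabla^2v|+|\nabla^3\zeta|\big)+CB\big(|\nabla v|+|\nabla^2\zeta|\big).
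\]
In the notation of Lemma \ref{linear}(ii), $\Phi$ is comparable to $\|w\|_{H^{-1}}^2+\|\delta\|^2$, and $\Psi$ is comparable to $\|w\|^2+\|\delta\|_{H^1}^2$. The Calder\'on--Zygmund, H\"older and Ladyzhenskaya inequalities give
\[
\|f_2\|_{W^{2,4/3}}\le C\|f_*\|_{4/3}\le C\|A\|_4\Psi^{1/2}+C\|B\|\,\Phi^{1/4}\Psi^{1/4}.
\]
Lemma \ref{linear}(ii) and Young's inequality now yield
\[
\Phi'+c\Psi\le C\big(1+\rho_{\theta_1}+\|A\|_4^4+\|B\|^2\big)\Phi+C|\gamma_1-\gamma_2|^2\|h_2\|^2 .
\]
By \eqref{basic}, Gronwall's inequality applies and gives the result.
\end{proof}

A solution on $[0,T]$ is called \emph{strong} if it belongs to the space $\mathcal X_T$ of pairs with
\[
u\in C([0,T];V)\cap L^2H^2\cap H^1L^2,\qquad\theta\in C([0,T];H^2)\cap L^2H^3\cap H^1H^1 .
\]
Here the first space in each product refers to time, and the norm of $\mathcal X_T$ is the sum of the six norms. The next lemma is also proved in the Appendix.

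\begin{lemma}\label{local}
For data in $V\times H^2$ there is a strong solution on an interval whose length depends only on the norm of the data. Strong solutions are smooth for $t>0$.
\end{lemma}

We turn to the a priori estimates. The first one replaces the missing dissipation.

\begin{lemma}\label{apriori}
Let $(u,\theta)$ be a strong solution on $[s,t]$. Then
\begin{equation}\label{cross}
\int_s^tY\le CE(s)+C(k_1-k_3)^2\int_s^t\|\nabla\theta\|_4^4,
\end{equation}
and, with $Z=\|\nabla^2u\|^2+\|\nabla^3\theta\|^2$,
\begin{equation}\label{high}
Y(t)+\int_s^tZ\le CY(s)\exp\Big(C(1+E(s))\int_s^tY\Big).
\end{equation}
\end{lemma}

\begin{proof}
Test \eqref{M1} with the divergence-free field $\nabla^\perp\theta$. We have $\nabla\theta\cdot\nabla^\perp\theta=0$ and $u\cdot\nabla u=\frac12\nabla|u|^2+\omega u^\perp$. Using \eqref{b}, we get
\[
\int\partial_tu\cdot\nabla^\perp\theta=-\int\omega\,u\cdot\nabla\theta-\int\A\nabla u:\nabla\nabla^\perp\theta+\int h\,b:\nabla^2\theta .
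\]
By \eqref{M2},
\[
\int u\cdot\nabla^\perp\partial_t\theta=-\int\omega\,\partial_t\theta=\int\omega\,u\cdot\nabla\theta-\int\omega\,(K:\nabla u+\gamma h).
\]
The transport terms cancel in the sum, so $X=\int u\cdot\nabla^\perp\theta$ satisfies
\[
X'=\int h\,b:\nabla^2\theta-\int\A\nabla u:\nabla\nabla^\perp\theta-\int\omega\,(K:\nabla u+\gamma h).
\]
From \eqref{h}, \eqref{acute} and Young's inequality,
\[
X'\ge c\|\nabla^2\theta\|^2-C\|\nabla u\|^2-C(k_1-k_3)^2\|\nabla\theta\|_4^4 .
\]
Since $|X|\le CE$, integration in time and \eqref{energy} give \eqref{cross}.

Next, differentiate \eqref{quasi}. The pair $(\partial_ku,\partial_k\theta)$ solves \eqref{lin} with $\phi=\theta$ and a forcing $f_1$ such that
\[
|f_1|\le C(|u|+|\nabla\theta|)(|\nabla u|+|\nabla^2\theta|)+C|\nabla\theta|^3 .
\]
By Ladyzhenskaya's inequality and $\|g\|_6^3\le C\|g\|_4^2\|\nabla g\|$,
\[
\|f_1\|^2\le C\big(\|u\|_4^2+\|\nabla\theta\|_4^2\big)Y^{1/2}Z^{1/2}+C\|\nabla\theta\|_4^4\,Y .
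\]
The quantity $\widetilde Y=\sum_k\mathcal E(\partial_ku,\partial_k\theta)$ is comparable to $Y$. Lemma \ref{linear}(i) and \eqref{basic} give $\widetilde Y'+cZ\le C(1+E)Y\widetilde Y$, and \eqref{high} follows.
\end{proof}

To handle the last term in \eqref{cross} for large data, we need the following Liouville theorem. Its hypothesis is equation \eqref{M1} with $u=0$.

\begin{lemma}\label{liouville}
Let $\theta:\R^2\to\R$ satisfy $\nabla\theta\in H^2(\R^2)$, and let $h$ be given by \eqref{h}. Suppose that
\begin{equation}\label{frozen}
\int h\,\mathcal L\psi=0\quad\text{for all }\psi\in C_0^\infty(\R^2),\qquad\mathcal L\psi:=b(\theta):\nabla^2\psi+\nabla^\perp\theta\cdot\nabla\psi .
\end{equation}
Then $\theta$ is constant.
\end{lemma}

\begin{proof}
We have $\nabla\theta\in L^2\cap L^\infty$ and $h\in L^2$. The operator $\mathcal L$ is uniformly elliptic, with Lipschitz leading coefficients and bounded drift. By density, \eqref{frozen} holds for compactly supported $\psi\in H^2$.

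Fix $f\in C_0^\infty(\R^2)$, and take $r$ so large that $f$ is supported in $B_{r/4}$. In this proof, $C$ may depend on $\|f\|$ and $\|\nabla\theta\|$, but not on $r$. By \cite[Theorem 9.15]{GT}, the problem
\[
\mathcal L\psi=f\ \text{ in }B_r,\qquad\psi=0\ \text{ on }\partial B_r,
\]
has a solution $\psi\in H^2(B_r)$. Aleksandrov's estimate \cite[Theorem 9.1]{GT} states that, on the unit disc, $\sup|\psi|\le C_0\|f\|_{L^2}$. The constant $C_0$ depends only on the ellipticity constants and the $L^2$ norm of the drift. That norm is invariant under scaling in two dimensions, so on $B_r$ we obtain
\begin{equation}\label{abp}
\sup|\psi|\le Cr .
\end{equation}
In $B_r\setminus B_{r/4}$ we have $|\dv(b\nabla\psi)|\le C|\nabla\theta||\nabla\psi|$. Multiply by $\eta^2\psi$, where $\eta$ is a cut-off supported in this annulus and equal to $1$ on $\mathcal A=B_{3r/4}\setminus B_{r/2}$. This gives
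\begin{equation}\label{cacc}
\int_{\mathcal A}|\nabla\psi|^2\le C\sup|\psi|^2\int\big(|\nabla\eta|^2+|\nabla\theta|^2\big)\le Cr^2 .
\end{equation}
Let $\chi$ be supported in $B_{3r/4}$, with $\chi=1$ on $B_{r/2}$ and $|\nabla^j\chi|\le Cr^{-j}$ for $j=1,2$. Then
\[
\mathcal L(\chi\psi)=f+e,\qquad e=2b\nabla\chi\cdot\nabla\psi+\psi\,\mathcal L\chi .
\]
The error $e$ is supported in $\overline{\mathcal A}$, and $\|\mathcal L\chi\|\le C/r$. Hence $\|e\|\le C$, by \eqref{abp} and \eqref{cacc}. Now \eqref{frozen} gives
\[
\Big|\int hf\Big|\le C\|h\|_{L^2(|x|\ge r/2)}\to0\qquad\text{as }r\to\infty .
\]
Since $f$ was arbitrary, $h=0$.

Thus $\theta$ solves $a(\theta):\nabla^2\theta+\frac12(a'(\theta)\nabla\theta)\cdot\nabla\theta=0$, which we read as a linear elliptic equation with bounded drift. By the maximum principle \cite[Theorem 9.1]{GT},
\[
\operatorname*{osc}_{B_r}\theta=\operatorname*{osc}_{\partial B_r}\theta\le\Big(2\pi r\int_{\partial B_r}|\nabla\theta|^2\Big)^{1/2}.
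\]
As $\nabla\theta\in L^2$, the right-hand side tends to zero along a sequence $r\to\infty$. So $\theta$ is constant.
\end{proof}

We can now bound $\int Y$ by the energy alone.

\begin{lemma}\label{uniform}
For every $E_0$ there is $L(E_0)<\infty$ such that $\int_0^TY\le L(E_0)$ for every $T$, every $\gamma\in[0,1]$, and every strong solution on $[0,T]$ with $E(0)\le E_0$.
\end{lemma}

\begin{proof}
Apply Ladyzhenskaya's inequality on unit balls and sum over a cover with bounded overlap, as in \cite{St}. This gives
\[
\|\nabla\theta\|_4^4\le C\Big(\sup_x\int_{B_1(x)}|\nabla\theta|^2\Big)\big(\|\nabla^2\theta\|^2+\|\nabla\theta\|^2\big).
\]
By \eqref{cross}, there are therefore $\varepsilon_0,C_1>0$ such that, for strong solutions on $[0,1]$ with energy at most $E_0$,
\begin{equation}\label{small}
\sup_{x\in\R^2,\ t\in[0,1]}\int_{B_1(x)}|\nabla\theta(t)|^2\le\varepsilon_0\quad\Longrightarrow\quad\int_0^1Y\le C_1E_0 .
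\end{equation}
Put $M=C_1E_0+1$. We claim that there is $\delta_0=\delta_0(E_0)>0$ with the following property: for every $\gamma\in[0,1]$ and every strong solution with energy at most $E_0$ on an interval $[s,t]$,
\begin{equation}\label{claim}
\int_s^tY=M\quad\Longrightarrow\quad E(s)-E(t)\ge\delta_0 .
\end{equation}
The lemma follows from this claim. Indeed, cut $[0,T]$ into consecutive intervals on which $\int Y=M$, and a last one on which $\int Y<M$. There are at most $E_0/\delta_0$ intervals of the first kind, so we may take $L=M(1+E_0/\delta_0)$.

Suppose that the claim fails along a sequence $(u_j,\theta_j,\gamma_j)$. The scaling
\[
(u,\theta)\mapsto\big(ru(rx,r^2t),\theta(rx,r^2t)\big)
\]
preserves the system, $\gamma$, the energy and $\int Y\,dt$. So we may assume $[s,t]=[0,1]$. Write $Q=\R^2\times(0,1)$. By \eqref{small}, after a translation in $x$ there are $t_j\in[0,1]$ with
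\begin{equation}\label{nontrivial}
\int_{B_1(0)}|\nabla\theta_j(t_j)|^2>\varepsilon_0 .
\end{equation}
By \eqref{energy}, $\nabla u_j\to0$ and $\gamma_jh_j\to0$ in $L^2(Q)$. Hence $u_j\to0$ in $L^4(Q)$. By \eqref{basic}, $\nabla\theta_j$ is bounded in $L^4(Q)$ and $h_j$ is bounded in $L^2(Q)$. Equation \eqref{M2} then shows that
\[
\partial_t\theta_j\to0\quad\text{in }L^2(Q).
\]
Choose $s_j\in[0,\frac12]$ with $Y_j(s_j)\le2M$. For every $t\in[0,1]$,
\[
\|\nabla\theta_j(t)-\nabla\theta_j(s_j)\|^2=-2\int_{s_j}^t\!\!\int\partial_t\theta_j\,\Delta\big(\theta_j-\theta_j(s_j)\big)\le C\sqrt M\,\|\partial_t\theta_j\|_{L^2(Q)} .
\]
Thus $\theta_j(t)-\theta_j(s_j)\to0$ in $H^1(\R^2)$, uniformly in $t$. Add to $\theta_j$ a multiple of $2\pi$ so that the mean of $\theta_j(s_j)$ over $B_1(0)$ stays bounded; this does not affect the equations. Then $\theta_j(s_j)$ is bounded in $H^2_{\rm loc}$. Along a subsequence,
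\[
\theta_j\to\theta\quad\text{in }C([0,1];H^1_{\rm loc}),
\]
where $\theta$ does not depend on time. By \eqref{nontrivial}, $\theta$ is not constant. By \eqref{high}, $\int_{1/2}^1Z_j$ is bounded, so $\nabla\theta\in H^2(\R^2)$. Also, $h_j$ converges weakly in $L^2(Q)$ to the molecular field $h$ of $\theta$.

Test \eqref{M1} with $\chi(t)v(x)$, where $\chi\in C_0^\infty(0,1)$, $v=\nabla^\perp\psi$ and $\psi\in C_0^\infty(\R^2)$. All terms containing $u_j$ tend to zero. Moreover, $K(\theta_j):\nabla v-v\cdot\nabla\theta_j$ converges strongly in $L^2(Q)$. In the limit,
\[
\int h\,\big(K(\theta):\nabla\nabla^\perp\psi-\nabla^\perp\psi\cdot\nabla\theta\big)=0 .
\]
By \eqref{b}, this is \eqref{frozen}. Lemma \ref{liouville} says that $\theta$ is constant, a contradiction. This proves \eqref{claim}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Uniqueness follows from Lemma \ref{stability}.

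Consider first data in $V\times H^2$ with energy at most $E_0$. As long as the strong solution exists, Lemma \ref{uniform} and \eqref{high} give
\begin{equation}\label{prop}
\int_0^tY\le L(E_0),\qquad Y(t)\le C(E_0)Y(s)\quad\text{for }s\le t .
\end{equation}
Testing \eqref{M2} with $\theta$ gives $\frac d{dt}\|\theta\|\le C(\|\nabla u\|+\|h\|)$. Therefore
\begin{equation}\label{L2}
\|\theta(t)\|\le\|\theta_0\|+C(E_0)\sqrt t .
\end{equation}
So the norm in $V\times H^2$ stays bounded on bounded intervals. By Lemma \ref{local}, the strong solution is global.

For general data \eqref{ic} with energy at most $E_0$, approximate them in $H\times H^1$ by data in $V\times H^2$ with energy at most $E_0+1$. The corresponding strong solutions satisfy \eqref{prop} and \eqref{L2} uniformly. By Lemma \ref{stability}, they form a Cauchy sequence in
\[
C([0,T];H^{-1}\times L^2)\cap L^2(0,T;L^2\times H^1)
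\]
for every $T$. Together with the uniform bounds, this convergence allows us to pass to the limit in \eqref{quasi}. The limit has $\partial_tu\in L^2(0,T;V')$ and $\partial_t\theta\in L^2(0,T;L^2)$. Hence it is continuous with values in $H\times H^1$, and it is a weak solution. It satisfies \eqref{L2} and $\int_0^\infty Y\le L(E_0+1)$. Statement (iii) now follows from Lemma \ref{stability}.

For almost every $s>0$ we have $(u,\theta)(s)\in V\times H^2$. By uniqueness, the solution is strong after such a time, so it is smooth for $t>0$. Averaging the second inequality in \eqref{prop} over $s\in(t/2,t)$ gives
\[
tY(t)\le C(E_0)\int_{t/2}^tY .
\]
This proves (ii). It also shows that $tY(t)\to0$ as $t\to\infty$.

It remains to prove that $E(t)\to0$. By \eqref{L2},
\[
\|\nabla\theta(t)\|^2\le\|\theta(t)\|\,\|\Delta\theta(t)\|\to0 .
\]
The stress in the first equation of \eqref{quasi} belongs to $L^2(\R^2\times(0,\infty))$. Testing that equation on $(0,t)$ with the fixed field $u(t)$, we find
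\[
\|u(t)\|^2\le\int u_0\cdot u(t)+C(E_0)\sqrt t\,\|\nabla u(t)\| .
\]
The last term tends to zero. Since $u(t)$ is bounded in $L^2$ and $\nabla u(t)\to0$, we also have $u(t)\rightharpoonup0$. Hence $\|u(t)\|\to0$, and (i) is proved.
\end{proof}

\section{Appendix: proofs of Lemmas \ref{linear} and \ref{local}}

\begin{proof}[\textbf{Proof of Lemma \ref{linear}}]
(i) Put $\ell=K:\nabla v+\gamma\,a:\nabla^2\zeta$, so that $\|\ell\|^2\le C\mathcal D$. Test the equations \eqref{lin} with $v$ and with
\[
-\dv(a\nabla\zeta)=-a:\nabla^2\zeta-a'\nabla\phi\cdot\nabla\zeta .
\]
The computation is justified by mollification, since $\nabla\phi$ and $\nabla\zeta$ belong to $L^4(\R^2\times I)$. The two terms $\int(a:\nabla^2\zeta)\,K:\nabla v$ cancel, and we obtain
\begin{align*}
\frac12\frac d{dt}\int\big(|v|^2+a\nabla\zeta\cdot\nabla\zeta\big)={}&-\int\A\nabla v:\nabla v-\gamma\|a:\nabla^2\zeta\|^2\\
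&-\int(a'\nabla\phi\cdot\nabla\zeta)\,\ell+\frac12\int\partial_t\phi\;a'\nabla\zeta\cdot\nabla\zeta\\
&-\int F:\nabla v-\int G\dv(a\nabla\zeta).
\end{align*}
Testing instead with $\nabla^\perp\zeta$ and $-\curl v$, and using \eqref{b}, we get
\begin{align*}
\frac d{dt}\int v\cdot\nabla^\perp\zeta={}&\int(a:\nabla^2\zeta)(b:\nabla^2\zeta)-\int\A\nabla v:\nabla\nabla^\perp\zeta-\int\ell\curl v\\
&-\int F:\nabla\nabla^\perp\zeta-\int G\curl v .
\end{align*}
By \eqref{acute}, the first three terms on the right add up to at least $c\|\nabla^2\zeta\|^2-C\|\nabla v\|^2$. Subtract $\kappa$ times the second identity from the first, with $\kappa$ small. In the terms containing $f_2$, integrate by parts to move one derivative onto $f_2$. With $J=\|v\|_4+\|\nabla\zeta\|_4$, this gives
\begin{align*}
\mathcal E'+c\mathcal D\le{}&C\|\nabla\phi\|_4\,J\,\mathcal D^{1/2}+C\|\partial_t\phi\|\,J^2\\
&+C\|f_1\|\big(\mathcal D^{1/2}+\|\nabla\phi\|_4J\big)+C\|\nabla f_2\|_{4/3}\,J .
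\end{align*}
For small $\kappa$, the functional $\mathcal E$ is comparable to $\|v\|^2+\|\nabla\zeta\|^2$, so $J\le C\mathcal E^{1/4}\mathcal D^{1/4}$. Young's inequality gives (i).

(ii) The pair $\partial_k(v,\zeta)$ solves \eqref{lin} with forcing $(\partial_kf_1+g)+\partial_kf_2$, where $|g|\le C|\nabla\phi|(|\nabla v|+|\nabla^2\zeta|)$. For every $\varepsilon>0$,
\[
\|g\|^2\le C\|\nabla\phi\|_4^2\,\Phi^{1/2}\Psi^{1/2}\le\varepsilon\Psi+C_\varepsilon\rho_\phi\Phi .
\]
Also, since $W^{2,4/3}\subset L^2$,
\[
\frac d{dt}\|\zeta\|^2\le C\Phi+C\big(\|f_1\|+\|f_2\|_{W^{2,4/3}}\big)\Phi^{1/2}.
\]
Apply (i) to $(v,\zeta)$ and to its two first derivatives, add the last inequality, and use $\Phi\le C\Psi$. This gives (ii).
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{local}}]
Let $U_0=(u_0,\theta_0)$ have norm at most $r$ in $V\times H^2$, and let $T\le1$.

We first solve \eqref{lin} with the time-independent angle $\phi=\sigma\theta_0$, where $0\le\sigma\le1$. By Lemma \ref{linear}(ii) and the equations, every solution in $\mathcal X_T$ satisfies
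\begin{equation}\label{maxreg}
\|(v,\zeta)\|_{\mathcal X_T}\le C(r)\big(\|(v,\zeta)(0)\|_{V\times H^2}+\|(F,G)\|_{L^2H^1}\big).
\end{equation}
For $\sigma=0$ the coefficients are constant. We truncate the data and the forcing in frequency, solve the resulting ordinary differential equation, and pass to the limit by \eqref{maxreg}. Changing $\sigma$ to $\sigma'$ amounts to adding a forcing whose norm in $L^2H^1$ is at most $C(r)|\sigma-\sigma'|\,\|(v,\zeta)\|_{\mathcal X_T}$. By \eqref{maxreg} and the contraction principle, solvability passes from $\sigma=0$ to $\sigma=1$ in finitely many steps.

Now write \eqref{quasi} as \eqref{lin} with $\phi=\theta_0$ and forcing $\mathcal F(U)$, where $U=(u,\theta)$. This forcing is a sum of terms of two types:
\[
\big(\tau(\theta)-\tau(\theta_0)\big)g,\qquad\tau(\theta)\,w_1w_2 .
\]
Here $\tau$ is a smooth periodic function, $g$ is a component of $(\nabla u,\nabla^2\theta)$, and $w_1,w_2$ are components of $(u,\nabla\theta)$. The map $\mathcal F:\mathcal X_T\to L^2H^1$ is smooth, because $H^2$ is an algebra that acts on $H^1$ by multiplication. Put $[f]=\|f\|_\infty+\|\nabla f\|_4$. Then
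\[
\|fg\|_{H^1}\le C[f]\,\|g\|_{H^1},\qquad[f]\le C\|f\|_{H^1}^{1/2}\|f\|_{H^2}^{1/2}.
\]
Since $\|\theta(t)-\theta(0)\|_{H^1}\le\sqrt T\,\|U\|_{\mathcal X_T}$, it follows that
\[
\sup_{t\le T}\,[\theta(t)-\theta(0)]+\Big(\int_0^T\big([u]^2+[\nabla\theta]^2\big)\Big)^{1/2}\le CT^{1/4}\|U\|_{\mathcal X_T}.
\]
Consider the set of $U$ with $U(0)=U_0$ and $\|U\|_{\mathcal X_T}\le\varrho$. On this set, $\mathcal F$ and its derivative in directions that vanish at $t=0$ have norm at most $C(\varrho)T^{1/4}$. Take $\varrho=2C(r)r+1$, and then $T=T(r)$ small. By \eqref{maxreg}, the contraction principle gives a strong solution.

Keep $\phi=\theta_0$ fixed and vary the data. The implicit function theorem shows that the solution in $\mathcal X_T$ depends smoothly on the data near $U_0$. We combine this with translation invariance, in the manner of Angenent \cite{An}. If $U_0\in H^{k+1}\times H^{k+2}$, then $y\mapsto U_0(\cdot+y)$ is of class $C^k$ with values in $V\times H^2$. By uniqueness, $y\mapsto U(\cdot+y)$ is of class $C^k$ near $y=0$, with values in $\mathcal X_T$. Hence all spatial derivatives of $U$ up to order $k$ belong to $\mathcal X_T$. In particular, $U(t)\in H^{k+2}\times H^{k+3}$ for almost every $t$.

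The time $T$ does not depend on $k$. So induction on $k$ shows that a strong solution lies in every Sobolev space for $t>0$, locally uniformly in time. Smoothness in time then follows from \eqref{quasi}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} S. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{115} (1990), 91--107.

\bibitem{BDL} D. Bresch, B. Desjardins and C.-K. Lin, On some compressible fluid models: Korteweg, lubrication, and shallow water systems, \emph{Comm. Partial Differential Equations} \textbf{28} (2003), 843--868.

\bibitem{CM} P. Constantin and N. Masmoudi, Global well-posedness for a Smoluchowski equation coupled with Navier--Stokes equations in 2D, \emph{Comm. Math. Phys.} \textbf{278} (2008), 179--191.

\bibitem{ER} T. M. Elgindi and F. Rousset, Global regularity for some Oldroyd-B type models, \emph{Comm. Pure Appl. Math.} \textbf{68} (2015), 2005--2021.

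\bibitem{Er} J. L. Ericksen, Conservation laws for liquid crystals, \emph{Trans. Soc. Rheol.} \textbf{5} (1961), 23--34.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GHLL} H. Gong, J. Huang, L. Liu and X. Liu, Global strong solutions of the 2D simplified Ericksen--Leslie system, \emph{Nonlinearity} \textbf{28} (2015), 3677--3694.

\bibitem{HX} M.-C. Hong and Z. Xin, Global existence of solutions of the liquid crystal flow for the Oseen--Frank model in $\R^2$, \emph{Adv. Math.} \textbf{231} (2012), 1364--1400.

\bibitem{HLW} J. Huang, F. Lin and C. Wang, Regularity and existence of global solutions to the Ericksen--Leslie system in $\R^2$, \emph{Comm. Math. Phys.} \textbf{331} (2014), 805--850.

\bibitem{LLWWZ} C.-C. Lai, F. Lin, C. Wang, J. Wei and Y. Zhou, Finite time blow-up for the nematic liquid crystal flow in dimension two, \emph{Comm. Pure Appl. Math.} \textbf{75} (2022), 128--196.

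\bibitem{LeiLiZhang} Z. Lei, D. Li and X. Zhang, Remarks of global wellposedness of liquid crystal flows and heat flows of harmonic maps in two dimensions, \emph{Proc. Amer. Math. Soc.} \textbf{142} (2014), 3801--3810.

\bibitem{Le} F. M. Leslie, Some constitutive equations for liquid crystals, \emph{Arch. Rational Mech. Anal.} \textbf{28} (1968), 265--283.

\bibitem{LTX} J. Li, E. S. Titi and Z. Xin, On the uniqueness of weak solutions to the Ericksen--Leslie liquid crystal model in $\R^2$, \emph{Math. Models Methods Appl. Sci.} \textbf{26} (2016), 803--822; arXiv:1410.1119.

\bibitem{LLW} F. Lin, J. Lin and C. Wang, Liquid crystal flows in two dimensions, \emph{Arch. Ration. Mech. Anal.} \textbf{197} (2010), 297--336.

\bibitem{LinLiuZhang} F. Lin, C. Liu and P. Zhang, On hydrodynamics of viscoelastic fluids, \emph{Comm. Pure Appl. Math.} \textbf{58} (2005), 1437--1471.

\bibitem{LXZ} F. Lin, L. Xu and P. Zhang, Global small solutions of 2-D incompressible MHD system, \emph{J. Differential Equations} \textbf{259} (2015), 5440--5485.

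\bibitem{LM} P.-L. Lions and N. Masmoudi, Global solutions for some Oldroyd models of non-Newtonian flows, \emph{Chinese Ann. Math. Ser. B} \textbf{21} (2000), 131--146.

\bibitem{SK} Y. Shizuta and S. Kawashima, Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation, \emph{Hokkaido Math. J.} \textbf{14} (1985), 249--275.

\bibitem{St} M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, \emph{Comment. Math. Helv.} \textbf{60} (1985), 558--581.

\bibitem{WW} M. Wang and W. Wang, Global existence of weak solution for the 2-D Ericksen--Leslie system, \emph{Calc. Var. Partial Differential Equations} \textbf{51} (2014), 915--962.

\bibitem{WWZ} M. Wang, W. Wang and Z. Zhang, On the uniqueness of weak solution for the 2-D Ericksen--Leslie system, \emph{Discrete Contin. Dyn. Syst. Ser. B} \textbf{21} (2016), 919--941.

\end{thebibliography}

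\end{document}
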